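\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,bbm}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},lmargin=80pt,tmargin=90pt]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\unit}{\mathbbm{1}}
\newcommand{\odd}{\bar{\unit}}
\newcommand{\cC}{\mathsf{C}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\cV}{\mathsf{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\Vecc}{\mathsf{Vec}}
\newcommand{\sVec}{\mathsf{sVec}}
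\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\RInd}{\mathrm{RInd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\AQ}{\mathrm{AQ}}

\begin{document}
\title[Fibre functors for stable tensor categories]{Fibre functors for stable tensor categories in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every fibre functor to $\Ver_{p^\infty}$ on the heart of a stable tensor $\infty$-category extends uniquely to the whole category. The proof shows that $\Ver_{p^\infty}$ is affine: derived invariants embed its derived category, and its affine algebraic geometry, into spectral (super) geometry over one $E_\infty$-ring.
\end{abstract}

\maketitle

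\section*{Introduction}

We show that the higher Verlinde categories, the expected targets of fibre functors on abelian tensor categories in positive characteristic, play the same role for symmetric monoidal stable $\infty$-categories. Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

In characteristic zero, every tensor category of moderate growth fibres over super vector spaces, by \cite{De}. In characteristic $p$ there is instead a chain of incompressible categories $\Ver_{p^n}$, see \cite{BE1, BEO, Co1}, and it is conjectured in \cite{BEO} that every tensor category of moderate growth fibres over their union $\Ver_{p^\infty}$. This was proved for Frobenius exact categories in \cite{CEO} and for finite categories in \cite{CF, OA}. Coulembier \cite{Co2} built a scheme theory on such categories, viewing them as the deepest bases for algebraic geometry. By \cite{Co3, CFNO}, his theory applies to $\Ver_{p^\infty}$.

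It is natural to ask whether this base remains the deepest one in homotopical algebra. Higher tannakian duality, as proposed in \cite{To} and studied for instance in \cite{Wa}, replaces a tensor category by a symmetric monoidal stable $\infty$-category with a $t$-structure. In characteristic zero no new target is needed, because a coconnective $E_\infty$-algebra whose $H^0$ is the base field has an augmentation, see \cite[\S 4.1]{Lu2}. In characteristic $p$ this fails, since a power operation can send a class of positive degree to $1$. One response, due to Nuiten and To\"en \cite{NT}, is to impose more structure than a symmetric monoidal one. If one keeps the structure and enlarges the target, one might expect new targets to appear in every cohomological degree.

Our main result, Theorem~\ref{ThmMain}, is that none appear. \emph{Every tensor functor from the heart of a stable tensor category $\cT$ to $\Ver_{p^\infty}$ extends, uniquely up to isomorphism, to a $t$-exact symmetric monoidal functor $\cT\to D^b(\Ver_{p^\infty})$.} Hence the $\infty$-categorical form of the conjecture in \cite{BEO} is equivalent to the abelian form. We do not prove the latter in general. Its known cases give a unique fibre functor on $\cT$ whenever the heart is finite, or Frobenius exact of moderate growth. The target is optimal: for odd $p$, no finite level of the chain suffices, even for categories with heart $\Vecc$.

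Behind this lies a geometric statement, Theorem~\ref{ThmAffine}. Let $\Omega$ be the $E_\infty$-algebra $\RHom(\unit,\unit)$ of $\Ver_{p^\infty}$. \emph{Derived invariants embed $D^b(\Ver_{p^\infty})$ fully faithfully into (super) $\Omega$-modules, and embed finitely generated commutative algebras in $\Ver_{p^\infty}$ fully faithfully into (super) $E_\infty$-algebras over $\Omega$.} The affine algebraic schemes of \cite{Co2} thus form a full subcategory of non-connective spectral super geometry over~$\Omega$.

In Section~\ref{SecCoh} we determine $H^\ast(\Omega)$ with its power operations. The underlying ring is the one conjectured in \cite{BE2}. What we need is that a class can be specified freely by the scalars into which the operations transform it. The triangularity argument used there goes back to Milnor and Madsen \cite{Mi, Mad}. In Section~\ref{SecConn} we deduce that every connected $\Omega$-algebra retracts onto $\Omega$. The passage from such a cofreeness property to the existence of points is inspired by \cite{BSY}, and one step follows the method of \cite{GH}. In Section~\ref{SecAff} we prove affineness, by showing that the unit and the odd line generate away from a locus of infinite codimension. Section~\ref{SecFib} contains the main theorem and Section~\ref{SecEx} some examples.

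\section{Preliminaries}

\subsection{Stable tensor categories}

\subsubsection{} As in \cite{Co2}, a {\bf tensor category} is an essentially small $k$-linear abelian rigid symmetric monoidal category with $\mathrm{End}(\unit)=k$ in which all objects have finite length. Tensor functors are $k$-linear, exact and symmetric monoidal.

For a tensor category $\cC$, we regard $D^b(\cC)$ as a symmetric monoidal stable $\infty$-category and set $D(\cC):=\Ind D^b(\cC)$. We use cohomological degrees. The category $D(\cC)$ has a $t$-structure with heart $\Ind\cC$, where $X\in D^{\ge a}$ if and only if $\Hom(M,X[i])=0$ for all $M\in\cC$ and $i<a$. The subcategories $D^{\ge a}$ are closed under filtered colimits, and $D^{\ge a}\otimes D^{\ge b}\subset D^{\ge a+b}$.

By an {\bf algebra} we mean an $E_\infty$-algebra, see \cite{Lu1}. An {\bf augmentation} is an algebra morphism to~$\unit$.

\begin{definition}
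A {\bf stable tensor category} is an essentially small $k$-linear symmetric monoidal stable $\infty$-category $\cT$, with biexact tensor product, equipped with a bounded $t$-structure whose heart $\cT^\heartsuit$ contains $\unit$, is closed under $\otimes$ and is a tensor category.
\end{definition}

In general, $\cT$ is not the derived category of its heart.

\subsection{Higher Verlinde categories}

\subsubsection{} Set $G=SL_2$. We follow the conventions of \cite{Ja}. Thus $B<G$ is the negative Borel subgroup, with unipotent radical $U\simeq\mathbb{G}_a$ and characters $k_j$, $j\in\mZ$. We have the simple, Weyl, induced and tilting modules $L(i),\Delta(i),\nabla(i),T(i)$. The complex $\RInd_B^Gk_i$ is $\nabla(i)$ for $i\ge0$, zero for $i=-1$ and $\Delta(-i-2)[-1]$ for $i\le-2$.

\subsubsection{}\label{Ver} We abbreviate $\cV_n=\Ver_{p^n}$ and $\cV=\bigcup_n\cV_n$. When $n$ is fixed, we write $q=p^n$ and $St=L(p^{n-1}-1)$. The finite tensor category $\cV_n$ receives a symmetric monoidal functor from $\Tilt G$. Since $K^b(\Tilt G)\simeq D^b(\Rep G)$, this extends to an exact symmetric monoidal functor
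$$F_n:\;D^b(\Rep G)\;\to\; D^b(\cV_n).$$
We use the following facts.
\begin{enumerate}
\item We have $F_nT(q-1)=0$, the object $F_nSt$ is non-zero and projective, and $F_n$ is fully faithful on tilting modules whose weights are smaller than $q-1$.
\item The simple objects of $\cV_n$ are the $F_nL(i)$ with $0\le i<(p-1)p^{n-1}$. The inclusion $\cV_n\subset\cV_{n+1}$ sends $F_nL(i)$ to $F_{n+1}L(pi)$. For odd $p$, the object $\odd:=F_nL((p-2)p^{n-1})$ is the odd line.
\end{enumerate}
For (1), where full faithfulness refers to morphisms in the hearts, see \cite[\S 3 and \S 4]{BEO}. For (2), see \cite{BEO} and \cite[Theorem~1]{Ne}. The functor in \cite{Ne} preserves bounded exact sequences, and hence agrees with $F_n$ where it is defined.

Since $T(q-1)\simeq St\otimes L((p-1)p^{n-1})$, fact (1) implies
\begin{equation}\label{EqKill}
F_nL((p-1)p^{n-1})=0.
\end{equation}
A $G$-module $M$ with weights smaller than $q-1$ is represented by a bounded complex of tilting modules with the same property. For such $M$, fact (1) therefore also gives
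\begin{equation}\label{EqSt}
\RHom_G(St,M)\;\xrightarrow{\sim}\;\RHom_{\cV_n}(F_nSt,F_nM).
\end{equation}

\subsubsection{} Let $\cS\subset\cV$ be $\sVec$ if $p$ is odd, and $\Vecc$ if $p=2$. We consider the $k$-algebra
$$\Omega\;:=\;\RHom_{\cV}(\unit,\unit)\;=\;\varinjlim\RHom_{\cV_n}(\unit,\unit).$$

\subsection{Power operations} We refer to \cite{May, La} for details.

\subsubsection{} Let $A$ be an algebra in $D(\cS)$. It is {\bf coconnective} if $H^{<0}(A)=0$, and {\bf connected} if moreover $H^0(A)=k$. Classes in $H^\ast(A)$ are always taken homogeneous, both for the degree and for the super grading. We call them bosonic or fermionic according to the latter. For odd $p$, the {\bf parity} of a class is its degree modulo $2$ if it is bosonic, and the opposite if it is fermionic. For $p=2$, every class is bosonic.

Let $e_i\in H^i(C_p,k)$ be the standard basis. We have $e_ie_j=e_{i+j}$, unless $p,i,j$ are all odd. The $C_p$-equivariant $p$-th power of a class $y$ is
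$$P(y)=\sum_{i\ge0}D_i(y)e_i,\qquad \deg D_i(y)=p\deg y-i.$$
The operations $D_i$ are natural, additive and preserve the super grading, and $D_i(ty)=t^pD_i(y)$ for $t\in k$. We have $P(1)=1$ and the Cartan formula $P(yz)=\pm P(y)P(z)$.

\subsubsection{}\label{Adm} For a sequence $I=(i_1,\ldots,i_r)$ of positive integers, possibly empty, we set $D_I=D_{i_r}\circ\cdots\circ D_{i_1}$. If $p=2$, we call $I$ {\bf admissible} if $i_1\ge\cdots\ge i_r$. If $p$ is odd, we call $I$ admissible for $y$ if
$$i_t=a_t(p-1)-\varepsilon_t,\quad\mbox{with}\quad a_t\ge1,\;\;\varepsilon_t\in\{0,1\},\;\; a_t-\varepsilon_t-a_{t+1}\in2\mZ_{\ge0}\;\mbox{ for }t<r,$$
and $a_1$ has the parity of $y$. Then $D_Iy$ has the parity of $a_r-\varepsilon_r$.

\subsubsection{}\label{FreeAlg} Let $\Free(y)$ be the free algebra on a class $y$ of arbitrary degree. Then $H^\ast(\Free(y))$ is the free commutative algebra (with signs given by parity, and polynomial if $p=2$) on the classes $D_Iy$ with $I$ admissible. We call these the {\bf generators}. By the Adem relations, every composite of operations applied to $y$ is a linear combination of $p^e$-th powers of generators, with $e\ge0$. See \cite[Chapter~I]{CLM} and \cite[Chapter~IX]{BMMS}. The fermionic case follows from the bosonic one, since the extended powers of a fermionic class are shifts of those of a bosonic class of the same parity.

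\section{The cohomology of the unit}\label{SecCoh}

We fix $n\ge1$ until \ref{DefId}.

\subsection{A graded algebra}

\subsubsection{} Consider the lax symmetric monoidal functor
$$J_n:=F_n\circ\RInd_B^G:\;D^b(\Rep B)\to D^b(\cV_n).$$
We have $J_n(k)=\unit$, and $J_n(M\otimes N)\simeq F_nM\otimes J_nN$ for every $G$-module $M$. We obtain a graded $k$-algebra
$$R_n\;:=\;\bigoplus_{j\in\mZ}\RHom_{\cV_n}(\unit,J_n(k_j)),$$
whose part of {\bf weight} $j=0$ is $\RHom_{\cV_n}(\unit,\unit)$. For $N\in D^b(\Rep B)$, the spaces
$$h^{s,j}(N):=\Hom_{D^b(\cV_n)}(\unit,J_n(N\otimes k_j)[s])$$
form a bigraded module over $H^\ast(R_n)=h(k)$. To a bidegree $(s,j)$ we attach the number
$$\delta\;=\;s+j/q.$$
The operation $D_i$ multiplies weights by $p$, so it changes $\delta$ into $p\delta-i$.

\subsubsection{} The algebra $R_n$ receives a morphism from $\bigoplus_j\RHom_B(k,k_j)$, which has cohomology $H^\ast(U,k)$. By \cite[\S 4]{CPSK}, this cohomology has generators $\lambda_i$ of bidegree $(1,-2p^i)$ for $i\ge0$, and $\mu_i$ of bidegree $(2,-2p^i)$ for $i\ge1$. For odd $p$, it is exterior on the $\lambda_i$ and polynomial on the $\mu_i$. For $p=2$, it is polynomial on the $\lambda_i$, and $\mu_{i+1}=\lambda_i^2$. Pullback along Frobenius raises all indices by one.

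By {\it loc.\ cit.}, $H^\ast(U,k)$ is detected on the finite subgroups $\mathbb{F}_{p^m}<U$. There $\lambda_i$ becomes $t\mapsto t^{p^i}$ and $\mu_i$ becomes its Bockstein, up to sign. The Steenrod operations for finite groups thus yield
\begin{equation}\label{EqPU}
\begin{aligned}
P(\lambda_i)&=\lambda_i^2+\lambda_{i+1}e_1&&\mbox{if $p=2$,}\\
P(\mu_i)&=\mu_i^p+\gamma\mu_{i+1}e_{2p-2},\quad P(\lambda_i)=\gamma'\lambda_{i+1}e_{p-1}+\gamma''\mu_{i+1}e_{p-2}&&\mbox{if $p>2$,}
\end{aligned}
\end{equation}
for non-zero scalars $\gamma,\gamma',\gamma''$ which depend only on $p$. We keep the names $\lambda_i,\mu_i$ for the images in $H^\ast(R_n)$.

\subsubsection{} For $r\ge 0$, consider the $B$-module $S_r=L((p-1)p^r)\otimes k_{(p-1)p^r}$. It is the $r$-th Frobenius twist of the space of polynomials of degree less than $p$ on $U$. Differentiation gives an exact sequence
\begin{equation}\label{EqFour}
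0\to k\to S_r\to S_r\otimes k_{2p^r}\to k_{2p^{r+1}}\to0,
\end{equation}
in which $S_r/k\simeq L((p-2)p^r)\otimes k_{p^{r+1}}$.

\begin{lemma}\label{LemPer}
The class $\mu_n$ is invertible in $H^\ast(R_n)$. If $p$ is odd, then $J_n(k_q)\simeq\odd[1]$.
\end{lemma}
\begin{proof}
By \eqref{EqKill}, we have $J_n(S_{n-1}\otimes N)=0$ for all $N$. Hence the class of \eqref{EqFour} for $r=n-1$ acts invertibly on $H^\ast(R_n)$. That class lies in $H^2(B,k_{-2q})$, which is spanned by $\mu_n$. Similarly $J_n(S_{n-1}/k)\simeq\unit[1]$, and for odd $p$ the left-hand side is $\odd\otimes J_n(k_q)$.
\end{proof}

\subsection{An upper bound}

\subsubsection{} We reindex the classes. Set $\kappa=2$ if $p$ is odd and $\kappa=1$ if $p=2$. For odd $p$, we put
$$x_i=\mu_{n-i}\;\;(0\le i<n),\qquad\xi_i=\lambda_{n-i}\;\;(1\le i\le n).$$
For $p=2$, we put $x_i=\lambda_{n-1-i}$ for $0\le i<n$, and there are no $\xi_i$. In both cases $x_0$ is invertible, of bidegree $(\kappa,-\kappa q)$, and
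$$\delta(x_i)=\kappa-\kappa p^{-i},\qquad\delta(\xi_i)=1-\kappa p^{-i}.$$
A {\bf monomial} is a formal expression
$$c\;=\;x_0^\ell\prod_{i\ge1}x_i^{m_i}\xi_i^{\varepsilon_i},\qquad\ell\in\mZ,\;\;m_i\ge0,\;\;\varepsilon_i\in\{0,1\},$$
where exponents of classes which do not exist are zero.

\begin{lemma}\label{LemBound}
In each bidegree, $\dim H^\ast(R_n)$ is at most the number of monomials. In particular, $H^\ast(R_n)$ vanishes where $\delta<0$.
\end{lemma}
\begin{proof}
For $N\in\Rep B$, let $f(N)=\sum\dim h^{s,j}(N)z^{(s,j)}$. By Lemma~\ref{LemPer}, $\delta$ is bounded below on the support of this series. We write $|c|$ for the bidegree of $c$, and we set $N_r=S_0\otimes\cdots\otimes S_{r-1}$, with $N_0=k$.

Tensoring \eqref{EqFour} with $N_r$ gives the coefficientwise inequality
$$f(N_r)\;\le\;(1+z^{|\lambda_r|})f(N_{r+1})+z^{|\mu_{r+1}|}f(N_r).$$
For $r\le n-2$ we have $\delta(\mu_{r+1})>0$, so we can iterate and find
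$$f(N_r)\;\le\;(1+z^{|\lambda_r|})f(N_{r+1})\sum_{m\ge0}z^{m|\mu_{r+1}|}.$$

It remains to compute $f(N_{n-1})$. With $b=p^{n-1}-1$, we have $N_{n-1}=St\otimes k_b$, so that
$$h^{s,j}(N_{n-1})=\Hom(F_nSt,F_n\RInd_B^G(k_{j+b})[s]).$$
By periodicity it suffices to consider $-q\le j+b\le q-1$. For $j+b=q-1$ the space is zero, since $\nabla(q-1)=T(q-1)$. Otherwise, by \eqref{EqSt}, we can compute it in $D^b(\Rep G)$. By \cite[II.7.2]{Ja}, $St$ is the only simple module in its block with highest weight smaller than $q-1$. Moreover $\Ext^\ast_G(St,St)=k$. The only contributions are therefore one dimension from $\nabla(b)$, in bidegree $(0,0)$, and one dimension from $\Delta(b)[-1]$, in bidegree $|\lambda_{n-1}|$. Hence
$$f(N_{n-1})=(1+z^{|\lambda_{n-1}|})\sum_{\ell\in\mZ}z^{\ell|\mu_n|}.$$
The resulting upper bound for $f(k)$ is the series which counts monomials. For $p=2$, we use $\mu_{r+1}=\lambda_r^2$ to see this.
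\end{proof}

\subsection{Operations on monomials}

\subsubsection{} By Lemma~\ref{LemBound}, the classes $\lambda_n$ and $\mu_{n+1}$ vanish in $H^\ast(R_n)$. With $x_{-1}=\xi_0=0$, and $\gamma=1$ if $p=2$, equations \eqref{EqPU} become
\begin{equation}\label{EqP}
P(x_i)=x_i^p+\gamma x_{i-1}e_{\kappa(p-1)},\qquad P(\xi_i)=\gamma'\xi_{i-1}e_{p-1}+\gamma''x_{i-1}e_{p-2}.
\end{equation}
For a monomial $c$ as above, we set
$$a_t=\sum_{i\ge t}(\kappa m_i+\varepsilon_i),\qquad i_t=a_t(p-1)-\varepsilon_t.$$
Let $I(c)$ be the sequence of the non-zero $i_t$. It is admissible for $c$, and it determines $c$ up to a power of $x_0$. We order sequences lexicographically, after extending them by zeros.

\begin{lemma}\label{LemTri}
For a monomial $c$, the class $D_{I(c)}c$ is a non-zero multiple of a power of $x_0$, and $D_Ic=0$ whenever $I>I(c)$.
\end{lemma}
\begin{proof}
We take the term of $P$ with the highest $e_i$ in each factor of $c$. Up to non-zero scalars, this is $x_{i-1}e_{\kappa(p-1)}$ for $x_i$ with $i\ge1$, it is $\xi_{i-1}e_{p-1}$ for $\xi_i$ with $i\ge2$, and it is $x_0e_{p-2}$ for $\xi_1$. Furthermore $P(x_0^\ell)=x_0^{p\ell}$. For odd $p$, at most one of these terms involves an odd $e_i$.

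By the Cartan formula, $D_ic=0$ for $i>i_1$, and $D_{i_1}c$ is a non-zero multiple of a monomial with exponents $m'_i=m_{i+1}$ and $\varepsilon_i'=\varepsilon_{i+1}$. The sequence of that monomial is $(i_2,i_3,\ldots)$, so we conclude by induction.
\end{proof}

\begin{prop}\label{PropBasis}
The monomials form a basis of $H^\ast(R_n)$.
\end{prop}
\begin{proof}
Distinct monomials of the same bidegree have distinct sequences. Given a non-trivial linear combination of them, let $I$ be the largest sequence which occurs. By Lemma~\ref{LemTri}, $D_I$ sends the combination to a unit. So the monomials are linearly independent, and they span by Lemma~\ref{LemBound}.
\end{proof}

For odd $p$ all monomials have even weight. By Lemma~\ref{LemPer}, it follows that $\RHom_{\cV}(\odd,\unit)=0$.

\subsubsection{}\label{DefId} For $d\ge1$, let $\cI_d$ be the set of sequences $I$, admissible for a bosonic class $y$ of degree $d$, for which $\deg D_Iy=0$.

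\begin{prop}\label{PropCofree}
For $d\ge1$, the set $\cI_d$ is finite and the map
$$H^d(\Omega)\;\to\;k^{\cI_d},\qquad c\mapsto(D_Ic)_I$$
is bijective.
\end{prop}
\begin{proof}
For each $n$, the assignment $c\mapsto I(c)$ embeds the set of monomials of bidegree $(d,0)$ into $\cI_d$.

Conversely, take $I\in\cI_d$ of length $r$, and $n>r$. For $p=2$ we write $a_t=i_t$ and $\varepsilon_t=0$. With $a_{r+1}=0$, the equations $\kappa m_t=a_t-\varepsilon_t-a_{t+1}$ define integers $m_t\ge0$. For $t=r$ and $p$ odd, this uses that $D_Iy$ has even parity. So $I=I(c)$ for a monomial $c$. Since $D_I$ acts on $\delta$ as it acts on degrees, and $\delta(D_Ic)=0$, we have $\delta(c)=d$. Also $\deg c\equiv a_1\equiv d$ modulo $\kappa$. After multiplication by a power of $x_0$, the monomial $c$ thus has bidegree $(d,0)$.

Each factor $x_i$ or $\xi_i$ of $c$ with $i\ge1$ has $\delta\ge1/3$, so there are at most $3d$ of them. The sum of the corresponding numbers $p^{-i}$ is an integer, and one of them is $p^{-r}$. Adding them in base $p$ requires at least $r$ carries, so $r<3d$. Hence $\cI_d$ is finite, and for $n>3d$ it is in bijection with the monomials of bidegree $(d,0)$.

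For such $n$, Lemma~\ref{LemTri} and Proposition~\ref{PropBasis} show that $\Ext^d_{\cV_n}(\unit,\unit)\to k^{\cI_d}$ is triangular, with diagonal entries non-zero multiples of powers of Frobenius. It is bijective since $k$ is perfect. We conclude by taking the colimit over $n$.
\end{proof}

\subsubsection{}\label{Theta} By \eqref{EqP}, the ring morphism $H^\ast(R_n)\to H^\ast(R_{n+1})$ given by $x_i\mapsto x_i$ and $\xi_i\mapsto\xi_i$ commutes with all $D_i$. By Proposition~\ref{PropCofree}, a monomial of weight zero therefore defines the same class in $H^\ast(\Omega)$ for every $n$ for which it exists. In particular, we have classes
$$\theta_i\;:=\;x_i^{p^i}/x_0\;\in\; H^{\kappa(p^i-1)}(\Omega),\qquad i\ge1,$$
where $\theta_i$ is defined over $\cV_n$ for all $n>i$.

\section{Connected algebras}\label{SecConn}

In this section, all algebras are in $D(\cS)$.

\subsection{Free coconnective algebras}

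\begin{prop}\label{PropFree}
Let $y$ have degree $d\ge0$. There is a morphism from $\Free(y)$ to a coconnective algebra $Q(y)$ with the following properties.
\begin{enumerate}
\item For every coconnective $A$, the map $\Map(Q(y),A)\to\Map(\Free(y),A)$ is an equivalence.
\item $H^\ast(Q(y))$ is the quotient of $H^\ast(\Free(y))$ by the generators of negative degree.
\end{enumerate}
\end{prop}
\begin{proof}
We work with non-unital algebras, and adjoin the unit at the end. They carry an extra grading by positive integers, called arity, with $y$ in arity $1$.

We start from $\Free(y)$. For $w=2,3,\ldots$ in turn, we let $Z_w$ be the truncation $\tau^{<0}$ of the arity $w$ part of the current algebra, and we take the pushout along $\Free(Z_w)\to0$. This does not change lower arities, and it replaces the arity $w$ part by its truncation $\tau^{\ge0}$. The colimit $Q$ is therefore coconnective. Part (1) holds because $\Map(Z_w,A)$ is contractible for coconnective~$A$.

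For part (2), let $\mT$ be the monad on graded (super) vector spaces induced by the free non-unital algebra monad. For a $\mT$-algebra $C$, let $\AQ_s(C)$ be its derived indecomposables, that is, the homology of the bar complex $\mT^\bullet C$. After adjoining units, coproducts of $\mT$-algebras are tensor products. So homotopy pushouts of simplicial $\mT$-algebras are derived tensor products, and $\AQ$ sends them to long exact sequences.

Let $N\subset H^\ast(\Free(y))$ be the subalgebra generated by the generators of negative degree. Operations preserve negative degrees, so by \ref{FreeAlg} and the Cartan formula, $N$ is a $\mT$-subalgebra. Let $C$ be the quotient in (2). With units adjoined, $H^\ast(\Free(y))$ is a free $N$-module, so $C$ is the homotopy pushout along $N\to0$. Now $\AQ_\ast(N)$ lies in negative degrees, and $\AQ_\ast$ of $H^\ast(\Free(y))$ is spanned by $y$. Consequently
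\begin{equation}\label{EqAQ}
\AQ_\ast(C)\mbox{ vanishes in degrees $t\ge0$ and arities $w\ge2$.}
\end{equation}

Set $H=H^\ast(Q)$. We prove that $C\to H$ is an isomorphism by induction on the arity $w$, the case $w=1$ being clear. In arity $w$, the bar complex of $C$ contains the constant simplicial object $C_w$, and the quotient depends only on the arities below $w$. The same holds for $H$. By induction and \eqref{EqAQ}, in arity $w$ and degrees $t\ge0$ we thus find that $\AQ_0(H)$ is the cokernel of $C_w\to H_w$, that $\AQ_1(H)$ is the kernel, and that $\AQ_s(H)=0$ for $s\ge2$.

The bar construction of $Q$ gives a spectral sequence from $\AQ_s(H)$ in degree $t$ to the cohomology in degree $t-s$ of the derived indecomposables of $Q$. It has finitely many columns in each arity, and its differentials go from $(s+r,t+r-1)$ to $(s,t)$, for $r\ge2$. So the kernel and cokernel above survive, and they contribute to degrees at least $-1$. By construction, however, the derived indecomposables of $Q$ in arity $w$ are $Z_w[1]$, which lies in degrees at most $-2$. Hence $C_w\to H_w$ is bijective in degrees $t\ge0$. In negative degrees both sides vanish.
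\end{proof}

\begin{definition}
A class $y$ of positive degree in a connected algebra is {\bf null} if $D_Iy=0$ for every admissible $I$ with $\deg D_Iy=0$.
\end{definition}

Morphisms of connected algebras preserve and reflect this property. In particular, in a connected algebra with an augmentation, every class of positive degree is null.

\subsubsection{}\label{Qplus} For $y$ of positive degree, we set
$$Q^+(y)\;:=\;Q(y)\otimes_{\bigotimes_zQ(z)}k,$$
where $z$ runs over the generators $D_Iy$ of degree zero and is sent to $0\in k$. For such $z$, the algebra $H^\ast(Q(z))$ is free commutative on $z$. Hence $Q^+(y)$ is connected, and its cohomology is free commutative on the generators of positive degree.

For connected $A$, the spaces $\Map(Q(z),A)$ are discrete. So Proposition~\ref{PropFree}(1) shows that homotopy classes of morphisms $Q^+(y)\to A$ correspond bijectively to null classes in $H^\ast(A)$ with the degree and super grading of $y$. The zero class in $k$ gives an augmentation of $Q^+(y)$.

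\subsection{Killing null classes}

\subsubsection{}\label{DegOne} Set $\varphi=D_{p-1}$, and let $z$ have degree $1$. An admissible sequence with $i_1>p-1$ takes $z$ to a non-positive degree. So, for bosonic $z$, the generators of $H^\ast(Q^+(z))$ are the $\varphi^rz$ with $r\ge0$, of degree $1$, together with, for odd $p$, the $D_{p-2}\varphi^rz$, of degree $2$. For fermionic $z$, the only generator is $z$.

\begin{lemma}\label{LemKill}
For a null class $y$ in a connected algebra $A$, there is a morphism from $A$ to a connected algebra under which $y$ vanishes.
\end{lemma}
\begin{proof}
Consider the morphism $Q^+(y)\to A$ from \ref{Qplus}, and let $W$ be its kernel on $H^1$. We first remove $W$ from $Q^+(y)$.

The space $H^1(Q^+(y))$ has the generators of degree $1$ as a basis. Let $g$ be a bosonic one. Then $\varphi g$ and, for odd $p$, also $D_{p-2}g$ are again generators. Indeed, this is clear if $p=2$ or $g=y$. In the remaining case $g$ has odd parity, so $a_r-\varepsilon_r$ is odd and positive, in the notation of \ref{Adm}. It follows that the bosonic part of $H^1(Q^+(y))$ is a free left module over the twisted polynomial ring $k[\varphi]$. For odd $p$, it also follows that $D_{p-2}$ maps this part injectively into the span of the generators of degree $2$.

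Left ideals in the domain $k[\varphi]$ are principal, so the bosonic part of $W$ is a free $k[\varphi]$-module too. Let $Z$ consist of a $k[\varphi]$-basis of it and a $k$-basis of the fermionic part of $W$. The elements of $Z$ are null, so they define a morphism
$$\bigotimes_{z\in Z}Q^+(z)\;\to\; Q^+(y).$$
By \ref{DegOne}, it sends the generators of the source to linearly independent elements in the span of the generators of the target. So the target is free over the source on cohomology. Therefore
$$E\;:=\;Q^+(y)\otimes_{\bigotimes_zQ^+(z)}k$$
is connected, with $H^1(E)=H^1(Q^+(y))/W$. Each $z\in Z$ vanishes in $A$. By \ref{Qplus}, the morphism to $A$ thus factors through $E$, and so does the augmentation. Note that $H^1(E)\to H^1(A)$ is injective.

The class $y$ vanishes in $A':=A\otimes_Ek$, and we claim that $A'$ is connected. The bar spectral sequence for $A'$ starts from
$$\bigoplus_{m\ge0}H^\ast(A)\otimes \bigl(H^{>0}(E)[1]\bigr)^{\otimes m}.$$
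This lies in non-negative degrees, and its degree zero part is $\bigoplus_mH^1(E)^{\otimes m}$. For $m\ge1$, the first differential has a component $H^1(E)^{\otimes m}\to H^1(A)\otimes H^1(E)^{\otimes(m-1)}$, which is injective. Hence $H^0(A')=k$.
\end{proof}

\begin{prop}\label{PropRetract}
Every connected $\Omega$-algebra $A$ in $D(\cS)$ admits an $\Omega$-algebra morphism to $\Omega$.
\end{prop}
\begin{proof}
Connected algebras are closed under filtered colimits. Applying Lemma~\ref{LemKill} transfinitely, we find connected algebras $A=A_0\to A_1\to\cdots$ such that all null classes of $A_t$ vanish in $A_{t+1}$. The colimit $A_\infty$ is connected and has no non-zero null classes. It suffices to show that $\Omega\to A_\infty$ is an equivalence.

It is injective on cohomology by Proposition~\ref{PropCofree}. Take $y\in H^d(A_\infty)$ with $d\ge1$. If $y$ is fermionic, then it is null, since $H^0(A_\infty)$ is bosonic. If $y$ is bosonic, Proposition~\ref{PropCofree} provides $c\in H^d(\Omega)$ with $D_Ic=D_Iy$ for all $I\in\cI_d$, so that $y-c$ is null. In both cases $y$ comes from $\Omega$.
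\end{proof}

\section{Affineness}\label{SecAff}

\subsection{Derived invariants}

\subsubsection{}\label{Gamma} Let $\Gamma$ be the right adjoint of $D(\cS)\to D(\cV)$. The bosonic part of $\Gamma X$ is $\RHom(\unit,X)$ and, for odd $p$, the fermionic part is $\RHom(\odd,X)$. The functor $\Gamma$ is lax symmetric monoidal and preserves colimits. We have $\Gamma\unit=\Omega$, by the observation after Proposition~\ref{PropBasis}.

So $\Gamma$ takes values in $\Omega$-modules in $D(\cS)$. As such, it has a symmetric monoidal left adjoint $\Lambda=-\otimes_\Omega\unit$. The unit $N\to\Gamma\Lambda N$ is an equivalence on free modules, and hence on all modules. Therefore $\Gamma$ annihilates the cone of $\Lambda\Gamma X\to X$, for every $X\in D(\cV)$.

\subsubsection{} We fix pairwise disjoint infinite sets $\Sigma_1,\Sigma_2,\ldots$ of positive integers. Let $\unit_a$ be the algebra in $D(\cV)$ obtained from $\unit$ by inverting the classes $\theta_i$ from \ref{Theta}, for all $i\in\Sigma_a$. We consider the localising tensor ideal
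$$\cN\;=\;\{X\in D(\cV)\mid X\otimes\unit_a=0\mbox{ for all }a\}.$$

\begin{lemma}\label{LemGen}
If $\Gamma X=0$, then $X\in\cN$.
\end{lemma}
\begin{proof}
Set $X'=X\otimes\unit_a$. This is a colimit of shifts of $X$, so $\Gamma X'=0$. It suffices to show that $\RHom(\unit,X'\otimes M)=0$ for every simple object $M$, say in $\cV_m$.

Choose $i\in\Sigma_a$ with $i\ge m$, and set $n=i+1$. The spaces
$$g^{s,j}=\Hom(\unit,X'\otimes J_n(k_j)[s])$$
form a module over $H^\ast(R_n)$. Since $\theta_i$ acts invertibly, so does $x_i=x_{n-1}$, which has weight $-\kappa p$. We have $g^{\ast,0}=0$. For odd $p$ we also have $g^{\ast,q}=0$, by Lemma~\ref{LemPer}, and $q$ is an odd multiple of $p$. Hence $g^{\ast,j}=0$ for all $j\in p\mZ$.

By \ref{Ver}(2), we have $M\simeq F_nL\simeq J_nL$ for a $G$-module $L$ with all weights in $p\mZ$. A composition series of $L$ as a $B$-module now gives the required vanishing.
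\end{proof}

\subsection{A Hartogs principle}

\begin{lemma}\label{LemHartogs}
Let $Y$ be in $D^b(\cV)$, or in $\Ind\cV_m$ for some $m$. Then $\RHom(X,Y)=0$ for all $X\in\cN$.
\end{lemma}
\begin{proof}
Let $K_a$ be the fibre of $\unit\to\unit_a$. The objects $K^{(r)}=K_1\otimes\cdots\otimes K_r$ form a tower over $\unit$. Fix a simple object $M$. By \ref{Ver}(2), for all large $n$ we have $M\simeq J_nL$, for a $G$-module $L$ whose dimension $c$ does not depend on $n$. We claim that
\begin{equation}\label{EqProZero}
\Hom(\unit,K^{(r+c)}\otimes M[s])\;\to\;\Hom(\unit,K^{(r)}\otimes M[s])
\end{equation}
is zero for all $r$ and $s$.

The object $K_a$ is a filtered colimit of the fibres $K(\eta)$ of morphisms $\eta:\unit\to\unit[\deg\eta]$, where $\eta$ is a non-empty product of classes $\theta_i$ with $i\in\Sigma_a$. An element in the source of \eqref{EqProZero} therefore comes from a morphism $\unit\to Y_{r+c}\otimes M[s]$ in some $D^b(\cV_n)$, where
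$$Y_t=K(\eta_1)\otimes\cdots\otimes K(\eta_t)$$
for such products $\eta_a$. We can take $n$ as large as we wish.

Up to units, the $\eta_a$ are monomials in disjoint sets of polynomial variables of $H^\ast(R_n)$, see Proposition~\ref{PropBasis}. So they form a regular sequence. It follows that $\bigoplus_{s,j}\Hom(\unit,Y_t\otimes J_n(k_j)[s])$, computed in $D^b(\cV_n)$, is a shift of $H^\ast(R_n)/(\eta_1,\ldots,\eta_t)$. Since $\eta_{t+1}$ acts injectively on this quotient, $Y_{t+1}\to Y_t$ induces zero on all $\Hom(\unit,-\otimes J_n(k_j)[s])$. By induction on the length of a $B$-module $N$, a composite of $\dim N$ such morphisms induces zero on $\Hom(\unit,-\otimes J_nN[s])$. Taking $N=L$ proves the claim.

Now let $Y$ be a direct sum of copies of $\unit$. The claim implies $\varprojlim_rK^{(r)}\otimes Y=0$. For $X\in\cN$, we have $\RHom(X,-\otimes\unit_a)=0$, so each $K^{(r)}\otimes Y\to Y$ induces an equivalence on $\RHom(X,-)$. Hence
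$$\RHom(X,Y)\;\simeq\;\RHom(X,\varprojlim K^{(r)}\otimes Y)\;=\;0.$$
Since $\cN$ is a tensor ideal, the same holds for $Y\otimes M$ with $M$ simple. Every object in the statement is a finite extension of shifts of such objects, as $\cV_m$ is a finite category.
\end{proof}

\begin{theorem}\label{ThmAffine}
Let $Y$ be in $D^b(\cV)$, or in $\Ind\cV_m$ for some $m$, and let $X\in D(\cV)$ be arbitrary.
\begin{enumerate}
\item The map $\RHom(X,Y)\to\RHom_\Omega(\Gamma X,\Gamma Y)$ is an equivalence.
\item If $X$ and $Y$ are algebras, then $\Gamma$ induces an equivalence from the space of algebra morphisms $X\to Y$ to the space of $\Omega$-algebra morphisms $\Gamma X\to\Gamma Y$.
\end{enumerate}
In particular, $\Gamma$ is fully faithful on $D^b(\Ver_{p^\infty})$, and on the category of finitely generated commutative algebras in $\Ind\Ver_{p^\infty}$.
\end{theorem}
\begin{proof}
By \ref{Gamma} and Lemma~\ref{LemGen}, the cone of $\Lambda\Gamma X\to X$ lies in $\cN$. So part (1) follows from Lemma~\ref{LemHartogs} and adjunction.

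The localisation of $D(\cV)$ with kernel $\cN$ is symmetric monoidal, see \cite[Proposition~2.2.1.9]{Lu1}, so it induces a localisation of the category of algebras. It inverts the algebra morphism $\Lambda\Gamma X\to X$, and $Y$ is local by Lemma~\ref{LemHartogs}. Hence $\Map(X,Y)\simeq\Map(\Lambda\Gamma X,Y)$, and part (2) follows by adjunction.

For the last sentence, note that a finitely generated algebra lies in some $\Ind\cV_m$.
\end{proof}

\section{Fibre functors}\label{SecFib}

\subsection{Existence of points}

\begin{theorem}\label{ThmPoints}
Let $A$ be an algebra in $D(\cV)$, and let $\bar A$ be the cone of $\unit\to A$.
\begin{enumerate}
\item If $\Gamma A$ is connected, for instance if $\bar A\in D^{\ge1}$, then $A$ has an augmentation.
\item If $\bar A\in D^{\ge2}$, then any two augmentations are homotopic.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Proposition~\ref{PropRetract} and Theorem~\ref{ThmAffine}(2), for $Y=\unit$.

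A homotopy between two augmentations is the same as an augmentation of their pushout $\unit\otimes_A\unit$. The bar construction gives an exhaustive increasing filtration of this pushout with layers $\bar A^{\otimes m}[m]$, for $m\ge0$. If $\bar A\in D^{\ge2}$, the $m$-th layer lies in $D^{\ge m}$. So part (1) applies to the pushout.
\end{proof}

\subsection{The main theorem}

\subsubsection{} A {\bf fibre functor} on a stable tensor category $\cT$ is a $k$-linear exact symmetric monoidal functor $\cT\to D^b(\Ver_{p^\infty})$ which is $t$-exact.

\begin{theorem}\label{ThmMain}
Let $\cT$ be a stable tensor category.
\begin{enumerate}
\item Let $\cC\subset\cT^\heartsuit$ be a tensor subcategory which contains all simple objects. Then every tensor functor $\cC\to\Ver_{p^\infty}$ extends to a fibre functor on $\cT$.
\item Restriction to the heart is a bijection from the isomorphism classes of fibre functors on $\cT$ to the isomorphism classes of tensor functors $\cT^\heartsuit\to\Ver_{p^\infty}$.
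\end{enumerate}
\end{theorem}
\begin{proof}
Recall that $D^b(\cC)$ is the quotient of $K^b(\cC)$, the free stable $\infty$-category on the additive category $\cC$, by the tensor ideal of acyclic complexes. So exact symmetric monoidal functors out of $D^b(\cC)$ correspond to symmetric monoidal functors out of $\cC$ which send short exact sequences to cofibre sequences. In particular, the inclusion of $\cC$ extends to $D^b(\cC)\to\cT$, and then to $D(\cC)\to\Ind\cT$. Let $\rho$ be the right adjoint of the last functor, and consider the algebra $A=\rho(\unit)$.

The $t$-structure on $\cT$ is bounded and $\cC$ contains all simple objects, so $\cC$ generates $\cT$. Hence $\rho$ is conservative. It also preserves colimits, and it satisfies the projection formula since $\cC$ is rigid. By \cite[Proposition~5.29]{MNN}, $\Ind\cT$ is therefore equivalent to the symmetric monoidal category of $A$-modules in $D(\cC)$.

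For $M\in\cC$, the morphism $\unit\to A$ induces the canonical map
$$\Ext^i_{\cC}(M,\unit)\;\to\;\Hom(M,A[i])=\Hom_{\cT}(M,\unit[i]).$$
This map is bijective for $i\le0$ and injective for $i=1$, so $\bar A\in D^{\ge1}$. If $\cC=\cT^\heartsuit$, it is moreover bijective for $i=1$ and injective for $i=2$, see \cite[3.1.17]{BBD}. In that case $\bar A\in D^{\ge2}$.

A tensor functor $F:\cC\to\cV$ induces a $t$-exact symmetric monoidal functor $F:D(\cC)\to D(\cV)$. By the universal property of module categories, see \cite[\S 4.8.5]{Lu1}, the space of its cocontinuous symmetric monoidal extensions to $\Ind\cT$ is the space of augmentations of $F(A)$. Such an extension sends the simple objects of $\cT^\heartsuit$ into $\cV$, so it restricts to a fibre functor on $\cT$. Conversely, every fibre functor which extends $F$ arises in this way.

By Theorem~\ref{ThmPoints}, the space of augmentations of $F(A)$ is non-empty, and it is connected if $\cC=\cT^\heartsuit$. This proves both parts.
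\end{proof}

\begin{corollary}\label{CorMain}
A stable tensor category $\cT$ has at most one fibre functor, up to isomorphism. It has one if and only if $\cT^\heartsuit$ admits a tensor functor to $\Ver_{p^\infty}$. This is the case if the simple objects of $\cT^\heartsuit$ lie in a tensor subcategory which is either
\begin{enumerate}
\item finite; or
\item Frobenius exact and of moderate growth.
\end{enumerate}
\end{corollary}
\begin{proof}
Any two tensor functors from a tensor category to $\Ver_{p^\infty}$ are isomorphic, by \cite[Proposition~4.2]{CFNO}. Every finite tensor category admits a tensor functor to some $\Ver_{p^n}$, by \cite{CF, OA}. Every Frobenius exact tensor category of moderate growth admits one to $\Ver_p$, by \cite{CEO}. All claims now follow from Theorem~\ref{ThmMain}.
\end{proof}

\section{Examples}\label{SecEx}

\subsection{The first obstruction}

\begin{example}
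Let $p=2$. The class $\theta_1\in H^1(\Omega)$ is that of the non-split self-extension of $\unit$ in $\Ver_4^+$, up to a scalar. By \eqref{EqP}, we have
$$P(\theta_1)=\theta_1^2+e_2,\qquad\mbox{so}\quad D_2\theta_1=1.$$
No algebra morphism from $\RHom_{\Ver_4^+}(\unit,\unit)$ to $k$ is compatible with this equation, which recovers the fact that $\Ver_4^+$ is not tannakian.

In Steenrod's notation, the equation reads $\mathrm{Sq}^{-1}\theta_1=1$. Since negative operations act non-trivially, the action on $H^\ast(\Omega)$ is not among those considered in \cite[\S 5]{BE2}, where only non-negative operations occur.
\end{example}

\subsection{Categories with trivial heart}

\begin{prop}
Let $p$ be odd. For every $n\ge1$, there is a stable tensor category with heart $\Vecc$ which admits no $k$-linear exact symmetric monoidal functor to $D^b(\Ver_{p^n})$.
\end{prop}
\begin{proof}
For odd $p$, no admissible sequence takes a bosonic class of degree $1$ to degree $0$. Hence there are no monomials of bidegree $(1,0)$, and $\Vecc$ is a Serre subcategory of $\cV_{n+1}$. The complexes in $D^b(\cV_{n+1})$ with cohomology in $\Vecc$ thus form a stable tensor category with heart $\Vecc$.

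A functor as in the statement would induce an algebra morphism
$$\RHom_{\cV_{n+1}}(\unit,\unit)\;\to\;\RHom_{\cV_n}(\unit,\unit).$$
By Lemma~\ref{LemTri} and Proposition~\ref{PropBasis}, every non-zero class in the source is sent to a non-zero scalar by some $D_I$. So the morphism is injective on cohomology. In the degree of $\theta_n$, however, Proposition~\ref{PropBasis} shows that the source has larger (finite) dimension than the target.
\end{proof}

\end{document}
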